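\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\wt}{\widetilde}
\nc{\hl}{\overset{\leftarrow}h{}}
\nc{\hr}{\overset{\rightarrow}h{}}
\nc{\Bun}{\on{Bun}}
\nc{\Mod}{\on{Mod}}
\nc{\It}{\on{ItMod}}
\nc{\Av}{\on{Av}}
\nc{\Hom}{\on{Hom}}
\nc{\Spr}{\on{Spr}}
\nc{\sym}{\on{sym}}
\nc{\gr}{\on{gr}}
\nc{\ev}{\on{ev}}
\nc{\id}{\on{id}}
\nc{\sgn}{\on{sign}}
\nc{\D}{\on{D}}
\nc{\He}{\on{H}}
\nc{\T}{\on{T}}
\nc{\RG}{\on{R}\!\Gamma}
\nc{\Ql}{\overline{\mathbb Q}_\ell}
\nc{\F}{\mathcal F}
\nc{\G}{\mathcal G}
\nc{\K}{\mathcal K}
\nc{\M}{\mathcal M}
\nc{\cL}{\mathcal L}
\nc{\cA}{\mathcal A}

\title{A short proof of the vanishing conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

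\begin{document}

\maketitle

\section*{Introduction}

\ssec{}

Let $X$ be a smooth connected projective curve of genus $g$, and $\Bun_n$ the stack of rank $n$ vector bundles on it. A local system $E$ on $X$ gives rise to averaging functors $\Av^d_E$, acting on sheaves on $\Bun_n$. Frenkel, Gaitsgory and Vilonen \cite{FGV} conjectured that $\Av^d_E=0$ if $E$ is irreducible of rank $m>n$ and $d>(2g-2)nm$. They showed that this implies the existence of a Hecke eigensheaf for $E$ on $\Bun_m$.

The case $n=1$ is a theorem of Deligne (see the appendix to \cite{Dr}). Over a finite field the conjecture was derived in \cite{FGV} from Lafforgue's work. Gaitsgory \cite{Ga1} proved it over any field, for $\ell$-adic sheaves, for D-modules, and for $\mathbb F_\ell$-sheaves with $\ell>d$. His proof is an induction on $n$. Most of it is the construction, by means of Whittaker categories, of a quotient of the derived category on which the Hecke functors are exact and which still detects cuspidal objects.

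Smaller characteristics of the coefficients are taken up in \cite{Ga2}, along the same lines. For D-modules the conjecture also follows from the generalized vanishing theorem, whose proof uses localization of Kac--Moody modules \cite{Ga3}. F{\ae}rgeman and Raskin \cite{FR} found a more direct construction of a quotient with exact Hecke functors, but, as they point out, it depends on the generalized vanishing theorem.

Here we prove the theorem of \cite{Ga1}, in all three settings, without making the Hecke functors exact. The proof uses no quotient category, no Whittaker functors, no cuspidality or constant terms, and no induction on $n$.

\ssec{}

The steps are easiest to describe if one pictures the Hecke functor as a rank $n$ local system $V$ on $X$. In this picture $\Av^d_E$ is the $d$-th exterior power of $\RG(X,E\otimes V)[1]$, and we want to show that this complex is a vector space of dimension $(2g-2)nm$.

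\medskip

First, we fix two points $x\neq y$ and replace $E[1]$ by the perverse sheaf $E^\natural$, obtained from its restriction to $X-\{x,y\}$ by $!$-extension at $x$ and $*$-extension at $y$. The expected dimension becomes $2gnm$. For trivial $E$, we show that the higher exterior powers do vanish, on all sheaves on $\Bun_n$. This comes down to linear algebra in $\Hom(\M,\M')$.

\medskip

Secondly, we pass from the trivial local system to an arbitrary one. By Artin's theorem, the two punctures make integration over the curve exact. Hence we can compare Euler characteristics in each perverse degree separately, and there is no cancellation between degrees to worry about.

\medskip

Thirdly, we show that for irreducible $E$ of rank $>n$, no perverse cohomology sheaf of a Hecke transform has a sub-object or a quotient of the form $E[1]\boxtimes Q$.

\medskip

Finally, $E^\natural$ is built from $E[1]$ and $2m$ skyscrapers. The third step allows us to remove the skyscrapers one at a time, and each removal lowers the bound by $n$. We arrive at $2gnm-2nm$.

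\ssec{}

Sect.~\ref{s:thm} contains the statement and some standard facts about Hecke functors. In Sect.~\ref{s:plan} we reduce the statement to Theorems \ref{t:punct} and \ref{t:lisse}. The latter is proved in Sect.~\ref{s:lisse}, and the former in Sects.~\ref{s:triv} and \ref{s:change}.

\ssec{Conventions}

The ground field $k$ is algebraically closed; this costs nothing, as vanishing can be checked over $\bar k$. We work either with \'etale sheaves, whose coefficient field $\Lambda$ is $\Ql$ or a finite field of characteristic $\ell$, where $\ell\neq\on{char}(k)$, or with algebraically constructible sheaves in the classical topology, where $k=\Lambda=\mathbb C$. For D-modules see Sect.~\ref{ss:dmod}. Irreducible means absolutely irreducible. Tate twists are ignored.

For a stack $Y$, objects of $\D(Y)$ are complexes that are bounded and constructible on each open substack of finite type. Exactness, the cohomology functors $h^j$ and the truncations $\tau$ refer to the perverse t-structure. Pull-backs along projections are often left out of the notation. The letter $p$ denotes any projection $Z\times\Bun_n\to\Bun_n$.

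\ssec{Borrowed ideas}

Comparing local systems of equal rank by Deligne's theorem on Euler characteristics is an idea of \cite{FGV} and \cite{Ga1}. The preliminaries in Sect.~\ref{s:thm} appear in those papers too, and we recall their proofs. Sect.~\ref{s:lisse} reworks the symmetric group argument of \cite[Sect.~3]{Ga1}, whose ideas are credited there to Bernstein; the difference is that we do not assume exactness of the Hecke functor. Sect.~\ref{s:triv} is a geometric form of the method of Godement and Jacquet \cite{GJ}. An unpunctured form, valid for cuspidal sheaves, is in Braverman's argument in the appendix to \cite{Ga1}, along with the passage from rank $1$ to rank $m$. Combining $!$- and $*$-extensions to make a direct image exact is Beilinson's device \cite{Be}.

\section{The theorem}\label{s:thm}

\ssec{}

Let $\Mod^r$ be the stack of embeddings $\M\subset\M'$ of rank $n$ bundles with quotient of length $r$. It is smooth. The maps $\hl,\hr:\Mod^r\to\Bun_n$ record $\M$ and $\M'$, and are proper. The map $s:\Mod^r\to X^{(r)}$ records the divisor of the determinant.

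The symmetric power $E^{(r)}$ of a local system is lisse over the multiplicity-free divisors. Let $\cL^r_E$ be the intermediate extension to $\Mod^r$ of its pull-back under $s$, placed generically in degree $0$. This is the pull-back of Laumon's sheaf \cite{La}. One defines
$$\Av^d_E(\F)=\hl_!\bigl(\cL^d_E\otimes\hr^*\F\bigr)[nd].$$

\begin{thm}\label{t:main}
Let $E$ be irreducible of rank $m>n$, let $d>(2g-2)nm$, and suppose that $d!$ is invertible in $\Lambda$. Then $\Av^d_E(\F)=0$ for all $\F\in\D(\Bun_n)$.
\end{thm}

Since $m\geq 2$, the fundamental group of $X$ is non-abelian, so $g\geq2$ and $d>n+1$. Accordingly, we assume throughout that $(n+1)!$ is invertible in $\Lambda$.

\ssec{}\label{ss:dmod}

Theorem \ref{t:main} implies its D-module version. Indeed, applied to $!$-direct images of the constant sheaf from points of $\Bun_n$, it shows that the kernel $(\hl\times\hr)_!\cL^d_E$ vanishes. By the Riemann--Hilbert correspondence, the corresponding regular holonomic kernel vanishes over $\mathbb C$. So does its $*$-version, by Verdier duality and the theorem for $E^*$. In characteristic $0$, any pair $(X,E)$ is defined over a subfield that embeds into $\mathbb C$, and the kernel commutes with extension of the ground field. Hence the functor vanishes on all D-modules.

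\ssec{Hecke functors}\label{ss:hecke}

Let $\It^r$ be the stack of chains $\M=\M_0\subset\dots\subset\M_r=\M'$ with steps of length $1$. We have the maps $\rho:\It^r\to\Mod^r$ and $\wt s:\It^r\to X^r$, and we write $\hl,\hr$ also for $\hl\rho,\hr\rho$. Both $\wt s\times\hl$ and $\wt s\times\hr$ are towers of $\mathbb P^{n-1}$-bundles over $X^r\times\Bun_n$. Put
$$\He^r(\F)=(\wt s\times\hl)_!\,\hr^*\F\in\D(X^r\times\Bun_n),\qquad \He=\He^1.$$
The same formula defines $\He^r:\D(S\times\Bun_n)\to\D(S\times X^r\times\Bun_n)$ for a scheme $S$ of parameters, and $\He^{a+b}=\He^a\circ\He^b$.

The map $\rho$ is small \cite{La}. Hence so is $\It^r\to\Mod^r\times_{X^{(r)}}X^r$, which is an isomorphism away from the diagonals. The direct image of $\Lambda$ under the latter map is thus the intersection complex, up to shift, and is equivariant for the symmetric group $\Sigma_r$. By the projection formula, $\He^r(\F)$ is $\Sigma_r$-equivariant, functorially in $\F$. These structures are compatible with $\He^{a+b}=\He^a\circ\He^b$, as one checks on the intersection complex away from the diagonals.

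For $z\in X$ and a complex $K$ on $X^r\times Y$, let $K_z\in\D(Y)$ be its restriction to $(z,\dots,z)\times Y$, {\it shifted by} $[-r]$. Let $t_z$ be the automorphism $\M\mapsto\M(z)$ of $\Bun_n$. A superscript $\sgn$ denotes the sign-isotypic summand.

\begin{lem}\label{l:wedge}
For $\F\in\D(S\times\Bun_n)$ we have, functorially,
$$\He^n(\F)_z^{\sgn}\simeq t_z^*\F[-n^2],\qquad \He^{n+1}(\F)_z^{\sgn}=0.$$
\end{lem}

\begin{proof}
Let $r\leq n+1$ and let $\M'/\M$ be supported at $z$. The fiber of $\rho$ over $(\M\subset\M')$ is the Springer fiber of the nilpotent operator by which a uniformizer acts on $\M'/\M$. If its Jordan type is $\mu$, the cohomology of this fiber is $\on{Ind}_{\Sigma_\mu}^{\Sigma_r}\Lambda$ as an ungraded representation \cite{BM,HS}. (This also holds in characteristic $\ell>r$, since the integral cohomology has no torsion.) So the sign representation occurs only if the operator is zero. In that case it occurs once, in the top degree $r(r-1)$ of the flag variety.

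The operator is zero exactly when $\M'\subset\M(z)$. This is impossible for $r=n+1$, and means $\M'=\M(z)$ for $r=n$. Now apply base change and the projection formula.
\end{proof}

\begin{lem}\label{l:ula}
Let $K=\He^r(\F)$, with $\F\in\D(S\times\Bun_n)$. If $C$ is a sub-quotient of some $h^j(K)$, then $C_z$ is perverse. Consequently, $C\mapsto C_z$ is exact on such sub-quotients, and $h^j(K)_z=h^j(K_z)$.
\end{lem}

\begin{proof}
The complex $K$ arises from $\Lambda_{X^r}\boxtimes\F$ by a smooth pull-back and a proper direct image, so it is universally locally acyclic over $X^r$ \cite{De}. Take a local coordinate at $z$ on the first factor. The vanishing cycles of $K$ for this coordinate are zero. Nearby and vanishing cycles, shifted by $[-1]$, are exact \cite[Sect.~4]{Il2}. So the vanishing cycles of $C$ are zero too, and the restriction of $C[-1]$ to $z\times X^{r-1}$ is perverse. This restriction is a sub-quotient of a cohomology sheaf of the restriction of $K$, which is universally locally acyclic over $X^{r-1}$. Repeat with the remaining factors.
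\end{proof}

\begin{lem}\label{l:box}
If $E$ is irreducible, the exact functor $Q\mapsto E[1]\boxtimes Q$, from perverse sheaves on $Y$ to perverse sheaves on $X\times Y$, is fully faithful, and its image is closed under sub-quotients.
\end{lem}

\begin{proof}
We may assume that $Y$ is of finite type. Full faithfulness follows from the K\"unneth formula and $\on{End}(E)=\Lambda$. The functor commutes with intermediate extension and preserves irreducibility of local systems, so it preserves simplicity. The last assertion follows by induction on the length.
\end{proof}

\ssec{}\label{ss:T}

For $\G\in\D(X)$ define an endofunctor of $\D(\Bun_n)$ by $\T_\G(\F)=p_!(\G\otimes\He(\F))$. By base change,
\begin{equation}\label{e:T}
\T_{\G_1}\cdots\T_{\G_r}(\F)=p_!\bigl((\G_1\boxtimes\dots\boxtimes\G_r)\otimes\He^r(\F)\bigr).
\end{equation}
Thus permutations of the factors induce isomorphisms between these compositions, natural in the $\G_i$ and in $\F$. In particular, $\Sigma_r$ acts on
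$$\T^r_\G(\F)=\hl_!\bigl(\Spr^r_\G\otimes\hr^*\F\bigr),\qquad\text{where }\Spr^r_\G:=\rho_!\,\wt s^{\,*}(\G^{\boxtimes r}),$$
through an action on $\Spr^r_\G$. Put
$$a_r=\sum_{\sigma\in\Sigma_r}\sgn(\sigma)\,\sigma.$$

Let $E$ be a local system. By the Koszul sign rule, $a_r$ acts on $\Spr^r_{E[1]}=\Spr^r_E[r]$ as $\sum\sigma$ acts on $\Spr^r_E$. By smallness, $\Spr^r_E$ is an intermediate extension from the multiplicity-free locus. So if $d!$ is invertible, the $\Sigma_d$-invariant summand of $\Spr^d_E$ is $\cL^d_E$. Therefore, up to a shift,
\begin{equation}\label{e:Av}
\Av^d_E(\F)\ \text{ is the image of the idempotent } a_d/d! \text{ on }\ \T^d_{E[1]}(\F).
\end{equation}

\section{Plan of the proof}\label{s:plan}

\ssec{}

Say that a perverse sheaf $\G$ on $X$ has {\it property} $(\mathrm V_r)$ if $a_r$ acts by zero on $h^j(\T^r_\G(\F))$ for all $j$ and all $\F\in\D(\Bun_n)$. By \eqref{e:Av}, we have to prove $(\mathrm V_d)$ for $E[1]$.

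Fix distinct points $x,y\in X$. For a local system $E$ on $X$, let $E^\natural$ be the extension of $E[1]|_{X-\{x,y\}}$ by $!$ at $x$ and by $*$ at $y$. It is perverse, and $E^\natural=E\otimes\Lambda^\natural$. We will prove the following two theorems.

\begin{thm}\label{t:punct}
For any local system $E$ of rank $m$, the sheaf $E^\natural$ has property $(\mathrm V_r)$ for all $r>2gnm$.
\end{thm}

Note that $r!$ need not be invertible here.

\begin{thm}\label{t:lisse}
Let $E$ be irreducible of rank $m>n$. For any $\F\in\D(\Bun_n)$ and any $j$, the sheaf $h^j(\He(\F))$ has no non-zero sub-object or quotient of the form $E[1]\boxtimes Q$.
\end{thm}

In the rest of this section we deduce Theorem \ref{t:main} from them. Let $E$ be irreducible of rank $m>n$. Let $\cA$ be the category of perverse sheaves on $X$ whose simple constituents are $E[1]$ or skyscrapers $\delta_z$. For fixed $\F$ and $j$ write
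$$\omega(\G_1,\dots,\G_r)=h^j\bigl(\T_{\G_1}\cdots\T_{\G_r}(\F)\bigr).$$

\begin{prop}\label{p:exact}
On $\cA$, the functor $\omega$ is exact in each variable.
\end{prop}

\begin{proof}
We may move the variable to the first place and absorb the others into $\F$, so let $r=1$. We claim that $p_!(\G\otimes P)[-1]$ is perverse for $\G\in\cA$ and $P=h^i(\He(\F))$. It suffices to treat simple $\G$. For $\G=\delta_z$ this is Lemma \ref{l:ula}.

For $\G=E[1]$ the complex in question is $p_!(E\otimes P)=p_*(E\otimes P)$, which lies in degrees $[-1,1]$. If it has non-zero cohomology $Q$ in degree $-1$ (resp., $1$), adjunction gives a non-zero map $E^*[1]\boxtimes Q\to P$ (resp., $P\to E^*[1]\boxtimes Q$). By Lemma \ref{l:box}, the image of this map contradicts Theorem \ref{t:lisse} for $E^*$. The claim is proved.

It follows that $\omega(\G)=p_!\bigl(\G\otimes h^{j+1}(\He(\F))\bigr)[-1]$. A short exact sequence in $\cA$ therefore gives a distinguished triangle of perverse sheaves, that is, a short exact sequence.
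\end{proof}

\begin{prop}\label{p:peel}
Let $\G\in\cA$, and let $\G'$ be the cokernel of an injection $\delta_z\to\G$, or the kernel of a surjection $\G\to\delta_z$. If $\G$ has property $(\mathrm V_{n+r})$, then $\G'$ has property $(\mathrm V_r)$.
\end{prop}

\begin{proof}
We treat the cokernel; for the kernel, reverse all the arrows. An exponent will denote a repeated argument. By assumption, the composition
$$\omega(\delta_z^n,\G^r)\to\omega(\G^{n+r})\xrightarrow{a_{n+r}}\omega(\G^{n+r})\to\omega(\G^n,\G'^{\,r})$$
is zero. A permutation outside $\Sigma_n\times\Sigma_r$ carries some $\delta_z$ to one of the last $r$ places. It contributes nothing, because $\delta_z\to\G\to\G'$ is zero. So the composition equals
$$\omega(\delta_z^n,\G^r)\twoheadrightarrow\omega(\delta_z^n,\G'^{\,r})\xrightarrow{a_n\otimes a_r}\omega(\delta_z^n,\G'^{\,r})\hookrightarrow\omega(\G^n,\G'^{\,r}).$$
The first map is surjective and the last is injective by Proposition \ref{p:exact}. Hence $a_n\otimes a_r=0$ on $\omega(\delta_z^n,\G'^{\,r})$.

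By Lemma \ref{l:wedge}, the image of $a_n$ on this object is $t_z^*\,h^{j-n(n-1)}(\T^r_{\G'}(\F))$, compatibly with the action of $\Sigma_r$. Since $t_z$ is an automorphism and $j$ and $\F$ are arbitrary, $\G'$ has property $(\mathrm V_r)$.
\end{proof}

\ssec{Proof of Theorem \ref{t:main}}

Let $\jmath:X-y\to X$ be the embedding. We have exact sequences in $\cA$:
$$0\to\delta_x^{\oplus m}\to E^\natural\to\jmath_*\jmath^*E[1]\to0,\qquad
0\to E[1]\to\jmath_*\jmath^*E[1]\to\delta_y^{\oplus m}\to0.$$
Since $d+2nm>2gnm$, Theorem \ref{t:punct} says that $E^\natural$ has property $(\mathrm V_{d+2nm})$. Applying Proposition \ref{p:peel} $2m$ times, we find that $E[1]$ has property $(\mathrm V_d)$. \qed

\section{Lisse sub-quotients of Hecke transforms}\label{s:lisse}

In this section we prove Theorem \ref{t:lisse}. Put $K=\He(\F)$, and suppose that $C=E[1]\boxtimes Q$ is a non-zero sub-object or quotient of $h^j(K)$. Fix $z\in X$. Number the factors of $X^{n+1}$ by $0,\dots,n$, so that in $\He^{n+1}(\F)=\He^n(K)$ the variable of $K$ has number $0$. Let $\Sigma_n\subset\Sigma_{n+1}$ be the stabilizer of $0$, and put
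$$P=h^{j+n^2}(\He^{n+1}(\F)).$$
By Lemmas \ref{l:wedge} and \ref{l:ula}, the sign component of $P_z$ for $\Sigma_{n+1}$ is zero. We will contradict this.

\begin{lem}\label{l:R}
There is a $\Sigma_n$-equivariant sub-quotient $R$ of $P$ that has the form $E[1]\boxtimes R'$ in the variable $0$, and such that $R_z$ has a non-zero sign component for $\Sigma_n$.
\end{lem}

\begin{proof}
Suppose that $C$ is a sub-object. Apply the functor $h^{j+n^2}\circ\He^n$ to the diagram $K\to\tau^{\geq j}K\leftarrow C[-j]$. We get a diagram of $\Sigma_n$-equivariant perverse sheaves
$$P\to P'\leftarrow P'',\qquad P''=E[1]\boxtimes h^{n^2}(\He^n(Q)).$$
Let $R\subset P'$ be the intersection of the two images. It is a sub-quotient of both $P$ and $P''$, so it has the required form by Lemma \ref{l:box}.

Let $\Theta$ be the operation of setting the variables $1,\dots,n$ equal to $z$, shifting by $[-n]$, and taking the sign component for $\Sigma_n$. By Lemma \ref{l:ula} with $S=X$, it is exact on the equivariant sub-quotients of $P$, $P'$ and $P''$. By Lemma \ref{l:wedge}, it turns our diagram into the pull-back under $t_z$ of
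$$h^j(K)\xrightarrow{\ \sim\ }h^j(K)\hookleftarrow C.$$
Hence $\Theta(R)=t_z^*C$. Setting the variable $0$ equal to $z$ as well, we find that the sign component of $R_z$ is $t_z^*Q^{\oplus m}\neq0$.

If $C$ is a quotient, start from $K\leftarrow\tau^{\leq j}K\to C[-j]$, and let $R$ be the quotient of $P'$ by the sum of the two kernels. The same argument applies.
\end{proof}

\ssec{}

Replace $\Bun_n$ by an open substack of finite type on which the sign component of $R_z$ is non-zero. Then $P$ has finite length. Let $\gr P$ be the associated graded of its socle filtration. It is semisimple and $\Sigma_{n+1}$-equivariant.

Define the {\it type} of a simple summand of $\gr P$ to be the set of $i\in\{0,\dots,n\}$ for which it has the form $E[1]\boxtimes(\cdot)$ in the variable $i$. Grouping the summands by type, we get
$$\gr P=\bigoplus_{J\subset\{0,\dots,n\}}P_J,$$
and $\sigma\in\Sigma_{n+1}$ carries $P_J$ to $P_{\sigma(J)}$. The stabilizer of $J$ is $\Sigma_J\times\Sigma_{J^c}$, where $J^c$ is the complement.

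We have
$$P_J\simeq E[1]^{\boxtimes J}\boxtimes N_J$$
for a perverse sheaf $N_J$ in the remaining variables. To see this, split off the factors one at a time. If $E[1]\boxtimes N$ has the form $E[1]\boxtimes(\cdot)$ in another variable, then so does $N^{\oplus m}$, by restricting the first variable to a point, and so does $N$, by Lemma \ref{l:box}. By the full faithfulness in that lemma, $N_J$ is $\Sigma_J\times\Sigma_{J^c}$-equivariant, compatibly with the displayed isomorphism.

\ssec{}

The socle filtration of $P$ induces a filtration of $R$. Its graded pieces are $\Sigma_n$-equivariant sub-quotients of $\gr P$, and in fact of $\bigoplus_{J\ni0}P_J$, by Lemma \ref{l:box}. By Lemmas \ref{l:ula} and \ref{l:R}, $\bigoplus_{J\ni0}(P_J)_z$ has a non-zero sign component for $\Sigma_n$. For $J\ni0$, the group $\Sigma_{J^c}$ lies in $\Sigma_n$ and preserves $P_J$. Hence there is a $J$ for which $(P_J)_z$ has a non-zero sign component for $\Sigma_{J^c}$.

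That component has the form $U^{\otimes J}\otimes N$. Here $U$ is the stalk of $E$ at $z$, and $N\neq0$ is a perverse sheaf with an action of $\Sigma_J$. Since $|J|\leq n+1\leq\dim U$, the representation $U^{\otimes J}$ contains the regular representation of $\Sigma_J$, spanned by the permutations of a product of distinct basis vectors. So $U^{\otimes J}\otimes N$ has a non-zero sign component for $\Sigma_J$.

Thus $(P_J)_z$ has a non-zero sign component for $\Sigma_J\times\Sigma_{J^c}$. The object induced from it to $\Sigma_{n+1}$ is a summand of $(\gr P)_z$. By Frobenius reciprocity, $(\gr P)_z$ has a non-zero sign component for $\Sigma_{n+1}$. By Lemma \ref{l:ula}, so does $P_z$. This is the desired contradiction. \qed

\section{The trivial local system}\label{s:triv}

The aim of this section is Theorem \ref{t:punct} for constant $E$.

\ssec{}\label{ss:adapted}

For a stack $Y$ over $X^{(r)}$, let $j_x:Y_x\to Y$ and $j_y:Y_y\to Y$ be the open substacks where the divisor avoids $x$ and $y$, respectively. Call $K\in\D(Y)$ {\it adapted} if both maps
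$$j_{x!}j_x^*K\to K\to j_{y*}j_y^*K$$
are isomorphisms. Let $\Phi$ be the functor of $*$-extension from $Y_x\cap Y_y$ to $Y_x$, followed by $j_{x!}$. For adapted $K$ we have $K=\Phi(K|_{Y_x\cap Y_y})$, functorially.

Smooth pull-backs and proper direct images over $X^{(r)}$ preserve adapted complexes. By the K\"unneth formula, $(E^\natural)^{\boxtimes r}$ is adapted on $X^r$, and $(E^\natural)^{\boxtimes r}\boxtimes\F$ is adapted on $X^r\times\Bun_n$. In particular, $\Spr^r_{\Lambda^\natural}$ is adapted on $\Mod^r$.

\begin{prop}\label{p:kernel}
For $r>2gn$, the complex $\Phi(\Lambda)$ on $\Mod^r$ satisfies $(\hl\times\hr)_!\Phi(\Lambda)=0$.
\end{prop}

Let us first derive the theorem for constant $E$ from this.

Over the multiplicity-free divisors, $\rho$ is a $\Sigma_r$-covering, and the endomorphism $\sum\sigma$ of $\rho_!\Lambda$ factors through $\Lambda$. Both $\rho_!\Lambda$ and $\Lambda$ are intermediate extensions from this locus, so the factorization holds on all of $\Mod^r$. Applying $\Phi$, we see that the action of $a_r$ on $\Spr^r_{\Lambda^\natural}$ factors through $\Phi(\Lambda)[r]$. Hence its action on $\T^r_{\Lambda^\natural}(\F)$ factors through a shift of $\hl_!(\Phi(\Lambda)\otimes\hr^*\F)$.

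The last complex is zero for $r>2gn$. Indeed, let $q$ be the restriction of $\hr$ to the fiber of $\hl$ over $\M$. The stalk at $\M$ is dual to $\on{RHom}(q_!\Phi(\Lambda),\mathbb D\F)$, where $\mathbb D$ is Verdier duality, and $q_!\Phi(\Lambda)=0$ by the proposition. So $a_r=0$ on $\T^r_{\Lambda^\natural}$ for $r>2gn$.

Now let $E=\Lambda^{\oplus m}$ and $r>2gnm$. Then $\T^r_{E^\natural}$ is a sum of copies of $\T^r_{\Lambda^\natural}$, indexed by the maps $c:\{1,\dots,r\}\to\{1,\dots,m\}$. Each $c$ has a fiber $J$ with $|J|>2gn$. The antisymmetrizer of $\Sigma_J$ kills the summand indexed by $c$, and $a_r$ is a left multiple of it. So $a_r=0$ on $\T^r_{E^\natural}$, as required.

\ssec{Proof of Proposition \ref{p:kernel}}

Fix bundles $\M,\M'$ with $\deg\M'-\deg\M=r$. The fiber of $\hl\times\hr$ over them is the open set of injective maps in $W=\Hom(\M,\M')$. For $z=x,y$ let $V_z=\Hom(\M_z,\M'_z)$ be the space of maps between the fibers, and let $u_z$ be the open embedding of the isomorphisms into $V_z$. Put
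$$V=V_x\times V_y,\qquad \K=u_{x!}\Lambda\boxtimes u_{y*}\Lambda,$$
and let $\ev:W\to V$ be the evaluation map.

We claim that $\Phi(\Lambda)$ restricts to $\ev^*\K$ on our fiber. By smooth base change, it is enough to show that the map from $\Mod^r$ to the stack $\on{Mat}_n/(GL_n\times GL_n)$, sending $\varphi:\M\to\M'$ to its fiber $\varphi_y$, is smooth.

Consider a small extension of Artinian rings, and choose lifts of $\M$ and $\M'$. The obstruction to lifting $\varphi$ with a prescribed fiber at $y$ lies in $H^1(X,\mathcal Hom(\M,\M')(-y))$. By changing the lift of $\M'$, we can alter it by any element of the image of $H^1(X,\mathcal End(\M')(-y))$. This image is everything, since the map $\mathcal End(\M')\to\mathcal Hom(\M,\M')$ given by $\varphi$ has torsion cokernel. The claim follows.

A map that is invertible at $x$ is injective, so $\ev^*\K$ has zero stalks on the rest of $W$. The stalk we are computing is therefore $\RG_c(W,\ev^*\K)$. Up to a shift, this is $\RG_c(V_0,\K)$, where $V_0=\ev(W)$.

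\ssec{}

Identify $V^*$ with $\Hom(\M'_x,\M_x)\times\Hom(\M'_y,\M_y)$ by the trace, and let $A\subset V^*$ be the annihilator of $V_0$. Applying Serre duality to the exact sequence
$$W\to V\to H^1\bigl(X,\mathcal Hom(\M,\M')(-x-y)\bigr),$$
we see that $A$ consists of the residues $\xi=(\xi_x,\xi_y)$ of maps $\psi:\M'\to\M\otimes\Omega(x+y)$. The target of $\psi$ has degree $\deg\M+2gn$, which is less than $\deg\M'$. So $\det\psi=0$, and {\it $\xi_y$ is singular for every $\xi\in A$}.

\begin{lem}\label{l:hyper}
For $\xi\in A$ and $c\in k$ we have $\RG_c\bigl(\{v\in V:\langle\xi,v\rangle=c\},\K\bigr)=0$.
\end{lem}

\begin{proof}
Write $\M'_y=L\oplus L'$, where $L$ is a line in $\ker\xi_y$. Let $\pi:V_y\to\Hom(\M_y,L')$ be the projection. It is a vector bundle, and its zero section $i$ consists of singular maps.

The complex $u_{y*}\Lambda$ is equivariant for the dilations of this bundle, since they come from automorphisms of $\M'_y$. The contraction principle states that $\pi_!\simeq i^!$ on such complexes (see \cite{Br,Ri}). Hence $\pi_!u_{y*}\Lambda=i^!u_{y*}\Lambda=0$, and so $(\id\times\pi)_!\K=0$. It remains to note that the linear form $\xi$ factors through $\id\times\pi$.
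\end{proof}

Consider $Z=\{(\xi,v)\in A\times V:\langle\xi,v\rangle=1\}$. Projecting to $A$ and using the lemma, we get $\RG_c(Z,\K)=0$. The other projection makes $Z$ a bundle of affine spaces over $V-V_0$, so $\RG_c(V-V_0,\K)=0$. The lemma with $\xi=0$ and $c=0$ gives $\RG_c(V,\K)=0$. Hence $\RG_c(V_0,\K)=0$, which proves Proposition \ref{p:kernel}. \qed

\section{Change of the local system}\label{s:change}

It remains to pass from $E_0=\Lambda^{\oplus m}$ to an arbitrary $E$ of rank $m$ in Theorem \ref{t:punct}.

\begin{lem}\label{l:artin}
On $X^{(r)}\times\Bun_n$, the cohomology sheaves of an adapted complex are adapted, and so are the kernels and cokernels of maps between adapted perverse sheaves. The functor $p_!$ takes adapted perverse sheaves to perverse sheaves.
\end{lem}

\begin{proof}
The varieties $(X-x)^{(r)}$ and $(X-y)^{(r)}$ are affine. We use Artin's theorem \cite[Sect.~4.1]{BBD}: for an affine morphism $f$, the functor $f_*$ is right exact and $f_!$ is left exact. It implies that $j_{x!}j_x^*$ and $j_{y*}j_y^*$ are exact, whence the first assertion.

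If $K$ is adapted and perverse, then $p_!K=(pj_x)_!\,j_x^*K$ lies in degrees $\geq0$. Since $p$ is proper, it also equals $(pj_y)_*\,j_y^*K$, which lies in degrees $\leq0$.
\end{proof}

\ssec{}

Fix $\F$, $j$ and $r>2gnm$. Let $\sym:X^r\times\Bun_n\to X^{(r)}\times\Bun_n$ be the natural map, and put
$$K_E=\sym_!\bigl((E^\natural)^{\boxtimes r}\otimes\He^r(\F)\bigr)
=\sym_!\,(\wt s\times\hl)_!\,(\wt s\times\hr)^*\bigl((E^\natural)^{\boxtimes r}\boxtimes\F\bigr).$$
The group $\Sigma_r$ acts on $K_E$, and $p_!K_E=\T^r_{E^\natural}(\F)$ by \eqref{e:T}. The second expression shows that $K_E$ is adapted, by Sect.~\ref{ss:adapted}.

Let $I_E$ be the image of $a_r$ on $h^j(K_E)$. By Lemma \ref{l:artin}, $p_!$ commutes with $h^j$ on adapted complexes and is exact on adapted perverse sheaves. Therefore $p_!I_E$ is perverse, and it is the image of $a_r$ on $h^j(\T^r_{E^\natural}(\F))$. We have to show that $p_!I_E=0$. By Sect.~\ref{s:triv}, we know that $p_!I_{E_0}=0$.

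\ssec{}

Since $\sym$ is finite and $E$ is lisse,
$$h^j(K_E)=\sym_!(E^{\boxtimes r}\otimes P),\qquad P=h^j\bigl((\Lambda^\natural)^{\boxtimes r}\otimes\He^r(\F)\bigr),$$
and $P$ does not depend on $E$.

Let $D\in X^{(r)}$, and trivialize $E$ on the strict henselization of $X$ at each point of $D$. This gives a $\Sigma_r$-equivariant isomorphism $E^{\boxtimes r}\simeq E_0^{\boxtimes r}$ over the strict henselization of $X^{(r)}$ at $D$. It induces an isomorphism $I_E\simeq I_{E_0}$ there. Indeed, for finite $\Lambda$ the trivialization extends to an \'etale neighborhood of $D$, and \'etale pull-back is exact. In characteristic $0$, $I_E$ is cut out by the idempotent $a_r/r!$, so its formation commutes with every pull-back. In the classical topology one uses small discs in place of henselizations.

We now invoke Deligne's theorem \cite[Sect.~2]{Il1}: {\it two constructible complexes on a proper $k$-scheme that are isomorphic on the strict henselization at every point have the same Euler characteristic.} (The $\ell$-adic case follows from that of finite coefficients by reducing lattices modulo $\ell$. In the classical topology the statement is elementary.)

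For $\M\in\Bun_n$, apply this to the restrictions of $I_E$ and $I_{E_0}$ to $X^{(r)}\times\M$. By proper base change, the stalks of $p_!I_E$ and $p_!I_{E_0}$ at $\M$ have the same Euler characteristic. So all stalks of the perverse sheaf $p_!I_E$ have Euler characteristic zero.

A non-zero perverse sheaf is a shifted non-zero local system on some open part of its support, and its stalks there have non-zero Euler characteristic. Hence $p_!I_E=0$. This proves Theorem \ref{t:punct}, and with it Theorem \ref{t:main}. \qed

\end{document}
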